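\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}{Definition}[section]

\begin{document}

\title[Logarithmic Euler fields and instability]{Logarithmic Euler fields and total instability of equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every critical point of a real analytic potential is totally unstable, in any dimension and for any kinetic term. This is Palamodov's total instability conjecture. The result persists under a magnetic field dominated by the potential, and in this form it contains the generic total instability theorem of Burgos. The proof rests on a logarithmic substitute for the Euler vector field, which exists for every real analytic germ.
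\end{abstract}

\maketitle

\section{Introduction}

Since the work of Chetaev \cite{Chetaev}, a standard way of proving the instability of an equilibrium has been to pair the velocity with a vector field $V$ on configuration space. If the flow of $V$ expands distances and lowers the potential where the latter is negative, then the pairing increases along every motion of negative energy, and these motions must escape. For a homogeneous potential one takes the Euler field $\sum x_i\partial_i$. Palamodov \cite{Pa20} deformed this field to cover potentials whose first homogeneous term has no critical point besides the origin.

For a degenerate potential, the region where it is negative may consist of thin curved channels of many different widths. The field has to follow all of them, and gluing local solutions produces shear terms that can destroy the expansion.

In this paper we take as a model the field $-\sum x_i\log|x_i|\,\partial_i$. It sends every monomial $m$ to $-m\log|m|$, whatever the exponents, and its rate of expansion tends to infinity at the origin. In particular, a bounded shear does no harm. We show that a field with these two properties, up to bounded errors, exists for every real analytic germ and every Riemannian metric. As a consequence, the genericity assumption in the total instability theorem of Burgos \cite{Burgos} can be removed.

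The construction uses two substantial published results, both stated below: the preparation theorem for subanalytic functions, and the finiteness principle of Fefferman and Shvartsman for Lipschitz selections. They produce a field that is only measurable, together with a family of ellipsoids telling how much it may be modified at each point. The field is then mollified, each component at the scale of the corresponding axis of the ellipsoid.

\subsection{Statement of the results}

On a neighbourhood of a point $p$ in a real analytic manifold of dimension $n$, consider the Lagrangian and its energy function
$$L(x,v)=g_x(v,v)/2+\mu_x(v)-U(x),\qquad H(x,v)=g_x(v,v)/2+U(x).$$
\textbf{The potential $U$ is real analytic, while the Riemannian metric $g$ and the magnetic potential $\mu$, a one-form, need only be of class $C^2$.} In terms of the Levi-Civita connection, the motions are the solutions of
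\begin{equation}\label{motion}
g(\nabla_{\dot x}\dot x,\,\cdot\,)=-dU-d\mu(\dot x,\,\cdot\,),
\end{equation}
and $H$ is constant along them. We assume that $p$ is a critical point of $U$, that $U(p)=0$ and that the germ of $U$ is not zero. Its first non-zero homogeneous term $U_l$ then has degree $l\geq2$. When $\mu$ is analytic, $d$ denotes its order of vanishing at $p$.

The point $p$ is \emph{totally unstable} if it has a neighbourhood in which no motion of negative energy remains for all positive time.

We work in an analytic chart in which $p=0$ and $g_0$ is the Euclidean product. The symbols $|\cdot|$, $\langle\cdot,\cdot\rangle$ and $\nabla U$ refer to this product, $\|\cdot\|$ is the corresponding norm of linear and bilinear maps, and $\B$ is the closed unit ball.

\begin{defi}\label{dominated}
The magnetic field is dominated by the potential if, on the part of $\{U<0\}$ lying in some neighbourhood of $p$,
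\begin{equation}\label{domination}
|x|\,\|d\mu\|\ \leq\ \vartheta\,\frac{l+2}{\sqrt2}\,|U|^{1/2}+\omega\,\big(dU(W)\big)^{1/2}.
\end{equation}
Here $\vartheta\in[0,1)$ is a constant, $\omega\geq0$ is a function tending to zero as $x\to0$, and $W$ is a $C^1$ vector field on that set such that $dU(W)\geq0$ and both $|W|/|x|$ and $\|DW\|$ are bounded.
\end{defi}

The choice $W=0$ is allowed. In particular, the zero magnetic field is dominated by every potential.

\begin{teo}\label{main}
For every real analytic potential and every magnetic field dominated by it, the point $p$ is totally unstable. More precisely, there is a closed ball $B$ centered at $p$ such that no motion of energy $h<0$ stays in $B$ during a closed time interval of length $\pi|h|^{-1/2}$.
\end{teo}

\begin{cor}[Total instability conjecture]\label{mechanical}
In the absence of magnetism, every critical point of a real analytic potential is totally unstable, for every kinetic term. If it is not a local minimum, then it is Lyapunov unstable.
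\end{cor}

For an isolated critical point, domination follows from a condition on the order of the magnetic potential.

\begin{cor}\label{orders}
Let $\mu$ be analytic. The point $p$ is totally unstable in each of the following cases.
\begin{enumerate}
\item $|\nabla U|\geq c|x|^\alpha$ on $\{U<0\}$ near $p$, with $c>0$, and $d>\alpha+1-l/2$. Such $c$ and $\alpha$ exist whenever $p$ is an isolated critical point.
\item Zero is a regular value of $U_l|_{S^{n-1}}$, and $d>l/2$.
\end{enumerate}
\end{cor}

The main theorem of \cite{Burgos} gives total instability when $d\geq l/2+1$ and $U$ lies in an open and dense set of germs, namely those for which $U_l|_{S^{n-1}}$ is a Morse function having zero as a regular value. It is contained in the second item, which drops the Morse condition and, for odd $l$, admits magnetic potentials of one degree less.

The conditions on the magnetic term are optimal in the following sense.

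\begin{prop}\label{sharp}
For every $l\equiv2\pmod4$, Theorem \ref{main} fails with any $\vartheta>1$, and the second item of Corollary \ref{orders} fails with $d=l/2$. Moreover, there is a polynomial system with an isolated critical point and $d\geq l/2+1$ that is not totally unstable.
\end{prop}

Thus the magnetism hypothesis of \cite{Burgos} has to be modified in any theorem covering all potentials. Concerning the zero energy level, we have the following form of the mechanical tightness introduced in that paper.

\begin{prop}\label{tightness}
In Theorem \ref{main}, the ball $B$ can be chosen so that every motion with $H\leq0$ staying in $B$ for all $t\geq0$ has zero energy and an omega-limit set made of fixed points. If $p$ is an isolated critical point, then all these motions converge to $(p,0)$, and if moreover $p$ is not a local minimum, then one of them is non-constant.
\end{prop}

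The instability results follow from a statement with no dynamics in it.

\begin{teo}[Logarithmic Euler field]\label{field}
There are $r,C>0$ and a $C^1$ vector field $V$ on $\{|x|<r,\ U\neq0\}$ such that, at every point of this set and for every vector $v$,
\begin{align}
\big|V+x\log|x|\big|&\leq C|x|,\label{V1}\\
\big|dU(V)+U\log|U|\big|&\leq C|U|,\label{V2}\\
g(\nabla_vV,v)&\geq\big(\log(1/|x|)-C\big)\,g(v,v).\label{V3}
\end{align}
\end{teo}

\subsection{Some history of the problem}

By the Lagrange-Dirichlet Theorem, a strict local minimum of the potential is a stable equilibrium. The question of a converse goes back to Lyapunov. The converse is false for smooth potentials, and its version for isolated non-minimum critical points of analytic potentials is Problem 1971-4 in Arnold's list \cite{Arnold}.

Regarding Lyapunov instability, two degrees of freedom were treated by Palamodov \cite{Pa77} and Taliaferro \cite{Ta}. Kozlov and Palamodov \cite{KP} found an asymptotic motion when $U_l$ takes negative values, and partial results in dimension three are in \cite{BP}. Very recently, Yuan \cite{Yuan} solved Arnold's problem by constructing a zero energy asymptotic motion at any non-minimum critical point, for the Euclidean metric and without magnetism. That paper explicitly asserts neither total instability nor an extension to other metrics. Corollary \ref{mechanical} provides both, by an unrelated method. We do not recover Yuan's asymptotic motion when the critical point is not isolated.

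Regarding total instability, Palamodov announced the general mechanical statement in \cite{Pa95}. His later survey \cite{Pa20} gives a criterion in terms of a vector field on $\{U<0\}$ and verifies it when $U_l$ has no non-zero critical point. A proof of the general statement was claimed in the preprint \cite{Burgos21}, but the subsequent literature does not regard the matter as settled: the conjecture is treated as open in \cite{Burgos}, and so is its consequence on Lyapunov instability in \cite{Burgos,EP}. Nothing from \cite{Pa95} or \cite{Burgos21} is used here. Our passage from Theorem \ref{field} to instability is the argument of Chetaev and Palamodov with a magnetic term added, and the new point is the existence of the field.

With magnetism, Lyapunov instability under a smallness condition on $\mu$ goes back at least to Hagedorn \cite{Hagedorn}, and the closest earlier work on total instability is \cite{Burgos}, based on the McGehee blowup. Finally, total instability is vacuous at a local minimum. The Lyapunov instability of non-strict minima, studied in \cite{BMP}, is a different problem and is not addressed here.

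\section{Lifting of vectors: subanalytic preliminaries}\label{lifting_section}

In this section we show that a tangent vector with controlled logarithmic derivatives can be lifted, keeping the control, to a space with more variables.

\emph{Subanalytic} will mean globally subanalytic, that is, definable in the structure $\R_{\rm an}$. Polynomials are subanalytic, and so is a function analytic near a closed ball and set equal to zero outside the ball. Subanalytic functions are differentiable almost everywhere, and the boundary of a subanalytic set has measure zero.

The following preparation theorem is due to Parusi\'nski \cite{Par} and to Lion and Rolin \cite{LR}. We quote it from \cite[Theorem 2.4]{CM}, keeping only the interiors of the pieces.

\begin{teo}[Preparation]\label{preparation}
Let $\G$ be a finite family of subanalytic functions of $(x,y)\in\R^m\times\R$, $m\geq0$. Up to a null set, $\R^{m+1}$ is a finite disjoint union of open subanalytic sets $O$ with the following property. There is a function $\theta(x)$, with $y\neq\theta(x)$ on $O$, such that each member of $\G$ can be written on $O$ as
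$$b_0\cdot u(b_1,\ldots,b_N),\qquad b_i=a_i(x)\,|y-\theta(x)|^{r_i}.$$
Here $\theta$ and the $a_i$ are analytic and subanalytic on the projection of $O$ to $\R^m$, the $r_i$ are rational, $b_1,\ldots,b_N$ are bounded on $O$, and $u$ is analytic and nowhere zero on a neighbourhood of the closure of $(b_1,\ldots,b_N)(O)$.
\end{teo}

For a number or a vector $z$, put
$$\lambda(z)=-z\log|z|,\qquad\lambda(0)=0.$$
On numbers, $\lambda$ obeys the Leibniz rule $\lambda(ab)=a\lambda(b)+b\lambda(a)$. On vectors, the inequality $|z_i|\log(|z|/|z_i|)\leq|z|$ gives
\begin{equation}\label{componentwise}
\big|\lambda(z)-(\lambda(z_1),\ldots,\lambda(z_n))\big|\leq\sqrt n\,|z|.
\end{equation}

Let $\F$ be a finite family of subanalytic functions on $\R^m$, all differentiable at $x$. For $\kappa\in\{0,1\}$ and $K>0$, define
$$E^\kappa_\F(x,K)=\big\{w\in\R^m:\ |d_xf(w)-\kappa\lambda(f(x))|\leq K|f(x)|\ \text{ for all }f\in\F\big\}.$$
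Directly from the definition,
\begin{equation}\label{difference}
w,w'\in E^1_\F(x,K)\quad\Longrightarrow\quad w-w'\in2K\,E^0_\F(x,1).
\end{equation}

From now on, $C$ denotes a positive constant, independent of the points and vectors under consideration, whose value may change from one line to the next.

\begin{lema}[Lifting]\label{lifting}
For every finite family $\G$ of subanalytic functions on $\R^m\times\R^k$, there are a finite family $\F$ of subanalytic functions on $\R^m$ and a constant $C\geq1$ such that the following holds at almost every $(x,y)$. Given $\kappa\in\{0,1\}$, $K\geq1$ and $w\in E^\kappa_\F(x,K)$, there is $w'\in\R^k$ with
$$(w,w')\in E^\kappa_\G\big((x,y),CK\big).$$
\end{lema}
\begin{proof}
Eliminating one variable at a time, it is enough to treat $k=1$. Apply Theorem \ref{preparation} and let $\F$ consist of all the coefficients $a_i$, for all pieces and all members of $\G$, extended by zero. At a point $(x,y)$ of a piece $O$, put $t=y-\theta(x)$ and
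\begin{equation}\label{lift_formula}
w'=d_x\theta(w)+\kappa\lambda(t).
\end{equation}
For a function $f$ on $O$, write $\delta f=df(w,w')-\kappa\lambda(f)$, evaluated at $(x,y)$. This operation obeys the Leibniz rule. By \eqref{lift_formula} we have $dt(w,w')=\kappa\lambda(t)$, hence $\delta(|t|^{r_i})=0$, and therefore
$$|\delta b_i|=|t|^{r_i}\,|\delta a_i|\leq K|b_i|.$$
For $i\geq1$ the function $b_i$ is bounded, so $|db_i(w,w')|\leq K|b_i|+|\lambda(b_i)|\leq CK$. By the chain rule, the factor $e=u(b_1,\ldots,b_N)$ satisfies $|de(w,w')|\leq CK$. Since $|e|$ lies between two positive constants, $|\delta e|\leq CK|e|$. The Leibniz rule now gives $|\delta(b_0e)|\leq CK|b_0e|$, which is the assertion.
\end{proof}

\begin{cor}\label{existence}
For every finite family $\G$ of subanalytic functions on $\R^n$, there are a constant $C$ and a measurable vector field $P$ with $P(x)\in E^1_\G(x,C)$ for almost every $x$.
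\end{cor}
\begin{proof}
Take $m=0$ in Lemma \ref{lifting}. The family $\F$ consists of constants, so the zero vector lies in $E^1_\F(0,K)$ for $K$ large. Its lift is given by $n$ successive applications of \eqref{lift_formula}, hence it is measurable.
\end{proof}

\section{Lipschitz fields adapted to the potential}\label{lipschitz_section}

In this section we define, at each point, a convex set of admissible modifications of a vector field. It varies in a Lipschitz way with the point, and we prove that it is large enough to absorb the ambiguity \eqref{difference}.

Fix $r>0$ such that $U$ and $g$ are defined on a neighbourhood of the closed ball $A=2r\B$, and put
$$\Omega=\{|x|<2r,\ U(x)\neq0\}.$$
When $U$ is included in a subanalytic family, it is extended by zero outside $A$. Let $G(x)$ be the positive square root of the matrix of $g_x$. It is of class $C^2$, and $g(v,w)=\langle Gv,Gw\rangle$.

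Denote by $\mathcal L$ the set of $1$-Lipschitz maps $X:A\to\R^n$ such that $X(0)=0$ and $|dU(G^{-1}X)|\leq|U|$ on $A$, and define
$$\Sigma(x)=\{X(x):\ X\in\mathcal L\},\qquad x\in A.$$
The set $\Sigma(x)$ is convex, symmetric and, by the Arzel\`a-Ascoli Theorem, compact. By definition,
\begin{equation}\label{Sigma_lipschitz}
\Sigma(y)\subset\Sigma(x)+|x-y|\,\B,
\end{equation}
\begin{equation}\label{Sigma_small}
|w|\leq|x|\quad\text{and}\quad|d_xU(G(x)^{-1}w)|\leq|U(x)|\qquad\text{for }w\in\Sigma(x).
\end{equation}
The map $x\mapsto U(x)\,e$ belongs to $\mathcal L$ for every sufficiently short vector $e$. Hence $\Sigma(x)$ has non-empty interior for $x\in\Omega$.

\begin{prop}\label{Sigma_large}
There is a finite family $\F$ of subanalytic functions on $\R^n$ such that, for almost every $x\in A$,
$$G(x)\,E^0_\F(x,1)\subset C\,\Sigma(x).$$
\end{prop}

This is an extension property in the spirit of the Lipschitz stratifications of Mostowski \cite{Mo} and Parusi\'nski \cite{Par}, where the preparation theorem originates. We derive it from the following case of the main theorem of \cite{FS}. In the terminology of that theory, $\Sigma$ is a core.

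\begin{teo}[Fefferman-Shvartsman]\label{finiteness}
There is a constant $\gamma$, depending only on $n$, with the following property. Let $\Phi$ assign a non-empty compact convex subset of $\R^n$ to each point of a metric space. If the restriction of $\Phi$ to every set of at most $2^n$ points has a $K$-Lipschitz selection, then $\Phi$ has a $\gamma K$-Lipschitz selection.
\end{teo}

\begin{proof}[Proof of Proposition \ref{Sigma_large}]
Let $N=2^n$. On the space of tuples $(x^0,\ldots,x^N)$ of points of $\R^n$, let $\G$ consist of the functions $U(x^a)$ and the coordinates of all the vectors $x^a$ and $x^a-x^b$. Lemma \ref{lifting} gives a family $\F$ of functions of $x^0$ and a constant $C_0$.

By Fubini's Theorem, almost every $x^0\in A$ is such that the conclusion of the lemma holds for almost every $(x^1,\ldots,x^N)$. Fix such a point and a vector $w^0\in E^0_\F(x^0,1)$. Then, for almost every $(x^1,\ldots,x^N)\in A^N$, there are vectors $w^1,\ldots,w^N$ such that, for $0\leq a,b\leq N$,
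\begin{equation}\label{configuration}
\begin{gathered}
|w^a|\leq C_0|x^a|,\qquad|d_{x^a}U(w^a)|\leq C_0|U(x^a)|,\\
|w^a-w^b|\leq C_0|x^a-x^b|.
\end{gathered}
\end{equation}
These conditions are closed and they bound the vectors. Passing to limits, \eqref{configuration} can be solved for every $(x^1,\ldots,x^N)\in A^N$.

Define $\Phi(x^0)=\{w^0\}$ and, at the other points of $A$,
$$\Phi(y)=\{w:\ |w|\leq C_0|y|,\ |d_yU(w)|\leq C_0|U(y)|\}.$$
By \eqref{configuration}, Theorem \ref{finiteness} applies with $K=C_0$. It gives a $\gamma C_0$-Lipschitz map $X$ with $X(x^0)=w^0$, $|X(y)|\leq C_0|y|$ and $|dU(X)|\leq C_0|U|$ on $A$. Since $G$ is Lipschitz, $GX\in C\mathcal L$ with $C$ independent of $x^0$ and $w^0$. Evaluating at $x^0$ concludes the proof.
\end{proof}

It will be convenient to replace the sets $\Sigma(x)$ by ellipsoids. The next lemma is a covering argument and is proved in Appendix \ref{ellipsoid_appendix}.

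\begin{lema}\label{ellipsoids}
There is a smooth map $M$ from $\Omega$ to the positive definite symmetric matrices, with bounded first derivatives, such that
$$M(x)\B\subset\Sigma(x)\subset C\,M(x)\B,\qquad x\in\Omega.$$
In particular, the eigenvalues of $M(x)$ are at most $|x|$.
\end{lema}

\section{The logarithmic Euler field I: measurable construction}

In this section we construct a field with the properties \eqref{V1} and \eqref{V2}. In place of \eqref{V3}, it satisfies an estimate on its increments.

\begin{prop}\label{rough}
There is a bounded measurable vector field $P$ on $A$ such that, almost everywhere,
\begin{equation}\label{P_estimates}
|P(x)-\lambda(x)|\leq C|x|,\qquad|dU(P)-\lambda(U)|\leq C|U|.
\end{equation}
Moreover, put $Y=GP$ and define $R$ by
\begin{equation}\label{expansion}
Y(y)=Y(x)+G(x)\,\lambda(y-x)+R(x,y).
\end{equation}
Then, for almost every $(x,y)\in\Omega\times A$ and every unit vector $\xi$,
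\begin{equation}\label{remainder}
|\langle R(x,y),\xi\rangle|\leq C\big(|M(x)\xi|+|y-x|\big).
\end{equation}
\end{prop}
\begin{proof}
Let $\F$ be the family in Proposition \ref{Sigma_large}. On the space of pairs $(y,x)$, let $\G$ consist of the functions $f(x)$, $f\in\F$, and the coordinates of $y-x$. Lemma \ref{lifting}, with $y$ as the base variable, gives a family $\F'$ of functions of $y$. Let $P$ be the field of Corollary \ref{existence} for the family
$$\F\cup\F'\cup\{U,x_1,\ldots,x_n\}.$$
The estimates \eqref{P_estimates} follow from the definition and \eqref{componentwise}. After a change on a null set, $P$ is bounded on $A$.

For almost every $(y,x)$, the vector $P(y)\in E^1_{\F'}(y,C)$ can be lifted. Using \eqref{componentwise} again, we obtain a vector $w'$ with
$$w'\in E^1_\F(x,C),\qquad|P(y)-w'-\lambda(y-x)|\leq C|y-x|.$$
Now write
\begin{align*}
R(x,y)={}&\big(G(y)-G(x)\big)P(y)+G(x)\big(P(y)-w'-\lambda(y-x)\big)\\
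&+G(x)\big(w'-P(x)\big).
\end{align*}
The first two terms have length at most $C|y-x|$. Both $w'$ and $P(x)$ lie in $E^1_\F(x,C)$. By \eqref{difference}, Proposition \ref{Sigma_large} and Lemma \ref{ellipsoids}, the third term therefore lies in $CM(x)\B$, and its product with $\xi$ is at most $C|M(x)\xi|$ in absolute value.
\end{proof}

\section{The logarithmic Euler field II: smoothing}

In this section we prove Theorem \ref{field}. A mollification of $Y$ at a single scale would not do. If the scale exceeds the shortest axis of the ellipsoid $M\B$, the control on $dU$ is lost, and if it is below the longest axis, the control on the derivative is lost. We use a different scale for each axis.

\begin{prop}\label{smoothing}
There is a smooth map $Z:\Omega\cap\{|x|<r\}\to\R^n$ such that
\begin{align}
Z(x)-Y(x)&\in C\,M(x)\B&&\text{almost everywhere},\label{Z_close}\\
\|DZ+(\log M)\,G\|&\leq C&&\text{everywhere}.\label{Z_derivative}
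\end{align}
\end{prop}

\begin{proof}[Proof of Theorem \ref{field}]
Put $V=G^{-1}Z$. By \eqref{Z_close}, $G(V-P)\in C\Sigma$ almost everywhere. Together with \eqref{Sigma_small} and \eqref{P_estimates}, this gives \eqref{V1} and \eqref{V2} almost everywhere, hence everywhere by continuity.

In particular $V$ is bounded. So are the derivatives of $G$ and the Christoffel symbols, hence $|G\,\nabla_vV-DZ(v)|\leq C|v|$. By \eqref{Z_derivative},
$$g(\nabla_vV,v)=\langle G\,\nabla_vV,Gv\rangle\geq\langle-(\log M)\,Gv,Gv\rangle-C|Gv|^2.$$
The eigenvalues of the symmetric matrix $-\log M(x)$ are at least $\log(1/|x|)$, and \eqref{V3} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smoothing}]
Let $\phi$ be a smooth even function supported in $\B$, with integral one. For $|x|<r$ and $0<s<r$, the mollification
$$\bar Y(x,s)=\int Y(x+sz)\,\phi(z)\,dz$$
is smooth in $(x,s)$. Let $\xi_1,\ldots,\xi_n$ be an orthonormal basis of eigenvectors of $M(x)$, with eigenvalues $\sigma_1,\ldots,\sigma_n\in(0,r)$, and define
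\begin{equation}\label{Z_definition}
Z(x)=\sum_i\,\langle\bar Y(x,\sigma_i),\xi_i\rangle\,\xi_i.
\end{equation}

\medskip\noindent\emph{Step 1: the derivative of $Z$.}
Let $(e_k)$ be any fixed orthonormal basis and put $\bar Y_k=\langle\bar Y,e_k\rangle$. Applying the scalar functions $\bar Y_k(x,\cdot)$ to the matrix $M(x)$, we can rewrite \eqref{Z_definition} as
\begin{equation}\label{Z_calculus}
Z(x)=\sum_k\bar Y_k\big(x,M(x)\big)\,e_k.
\end{equation}
Thus $Z$ does not depend on the choice of eigenvectors. It is also smooth. Indeed, locally we may cut off $\bar Y_k$ in the variable $s$, and Fourier inversion expresses $\bar Y_k(x,M)$ as the integral in $\tau$ of $e^{i\tau M}$ against a Schwartz function of $\tau$ that depends smoothly on $x$.

For a smooth function $\eta$ of one variable, let $\eta[\sigma,\sigma']$ be the divided difference $(\eta(\sigma)-\eta(\sigma'))/(\sigma-\sigma')$, equal to $\eta'(\sigma)$ if $\sigma=\sigma'$. The Daleckii-Krein formula \cite[Theorem V.3.3]{Bhatia} says that the derivative of $M\mapsto\eta(M)$ in a symmetric direction $S$ has the entries $\eta[\sigma_i,\sigma_k]\,S_{ik}$ in an orthonormal eigenbasis of $M$.

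Fix $x$, take $e_k=\xi_k$ in \eqref{Z_calculus}, and put
$$\eta_k(s)=\langle\bar Y(x,s)-Y(x),\xi_k\rangle.$$
For a unit vector $v$ we get
\begin{equation}\label{DK}
\langle\partial_vZ,\xi_i\rangle=\langle(\partial_v\bar Y)(x,\sigma_i),\xi_i\rangle+\sum_k\eta_k[\sigma_i,\sigma_k]\,\langle(\partial_vM)\xi_k,\xi_i\rangle,
\end{equation}
where $\partial_v\bar Y$ is the derivative in the first variable.

\medskip\noindent\emph{Step 2: estimates at a fixed scale.}
Assume that \eqref{remainder} holds at $x$ for almost every $y$, as it does for almost every $x$. With $\psi=-n\phi-\langle z,\nabla\phi\rangle$, we have
$$\partial_s\bar Y=\frac1s\int Y(x+sz)\,\psi(z)\,dz,\qquad\partial_v\bar Y=-\frac1s\int Y(x+sz)\,\partial_v\phi(z)\,dz.$$
Substitute \eqref{expansion} in these integrals and in the one defining $\bar Y$. The functions $\phi$ and $\psi$ are even, $\psi$ has integral zero, and $\lambda$ is odd. Hence only $R$ contributes to $\eta_k$ and $\eta_k'$, and \eqref{remainder} gives
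\begin{equation}\label{eta}
|\eta_k(s)|\leq C(\sigma_k+s),\qquad|\eta_k'(s)|\leq C\,\frac{\sigma_k+s}{s}.
\end{equation}
In $\partial_v\bar Y$, the constant $Y(x)$ contributes nothing. Since $\int z\,\partial_v\phi\,dz=-v$, the term $G(x)\lambda(sz)$ contributes
$$G(x)\int z\,(\log s+\log|z|)\,\partial_v\phi(z)\,dz=-(\log s)\,G(x)v+O(1).$$
Bounding the contribution of $R$ by \eqref{remainder}, we obtain
\begin{equation}\label{space_derivative}
\big|\langle\partial_v\bar Y(x,s)+(\log s)\,G(x)v,\ \xi_i\rangle\big|\leq C\,\frac{\sigma_i+s}{s}.
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.}
By \eqref{eta}, $|\langle Z-Y,\xi_i\rangle|=|\eta_i(\sigma_i)|\leq C\sigma_i$ for every $i$, which is \eqref{Z_close}.

The divided differences in \eqref{DK} are bounded. If $\sigma_i\geq\sigma_k/2$, this follows from the mean value theorem and the second inequality in \eqref{eta}. If $\sigma_i<\sigma_k/2$, the first inequality gives $|\eta_k(\sigma_k)-\eta_k(\sigma_i)|\leq C\sigma_k$, while $\sigma_k-\sigma_i>\sigma_k/2$. Since $\partial_vM$ is bounded, so is the sum in \eqref{DK}. Taking $s=\sigma_i$ in \eqref{space_derivative}, we conclude that
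$$\big|\langle\partial_vZ,\xi_i\rangle+(\log\sigma_i)\langle Gv,\xi_i\rangle\big|\leq C,\qquad i=1,\ldots,n.$$
This is \eqref{Z_derivative} at almost every point, hence at every point by continuity.
\end{proof}

\section{Total instability I: dominated magnetic fields}

In this section we prove the instability results of the introduction. They all follow from the existence of a Chetaev function. A dot denotes the derivative along the motions.

\begin{prop}\label{Chetaev}
If the magnetic field is dominated by the potential, then there are a closed ball $B$ centered at $p$ and a $C^1$ function $F(x,v)$, defined for $x\in B$ with $U(x)<0$, such that
$$F^2\leq g(v,v),\qquad\dot F\geq g(v,v)+|U|\qquad\text{wherever }H\leq0.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
On a motion of energy $h<0$ we have $U\leq h$. While the motion stays in $B$, we therefore have $\dot F\geq F^2+|h|$, that is,
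$$\frac d{dt}\arctan\big(F\,|h|^{-1/2}\big)\geq|h|^{1/2}.$$
This cannot hold on a closed interval of length $\pi|h|^{-1/2}$. The velocity is bounded on the energy level over $B$, so the motion is defined until it leaves $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mechanical}]
The first assertion is the case $\mu=0$. If $p$ is not a local minimum, then there are points with $U<0$ arbitrarily close to $p$, and the motions starting at rest from them leave $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{orders}]
Take $W=|x|^{2-l}\,\nabla U$. As $U$ vanishes to order $l$, both $|W|/|x|$ and $\|DW\|$ are bounded. In the first case,
$$\big(dU(W)\big)^{1/2}=|x|^{1-l/2}\,|\nabla U|\geq c\,|x|^{\alpha+1-l/2},\qquad|x|\,\|d\mu\|\leq C|x|^d,$$
so \eqref{domination} holds with $\vartheta=0$. At an isolated critical point, $c$ and $\alpha$ exist by the \L ojasiewicz inequality. In the second case, the hypothesis and Euler's identity show that $\nabla U_l$ has no zero on the unit sphere. Hence the first case applies with $\alpha=l-1$.
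\end{proof}

\begin{proof}[Proof of Proposition \ref{tightness}]
Consider a non-constant motion with $H\leq0$ staying in $B$. By Theorem \ref{main}, its energy is zero. At a time when $U=0$ the velocity vanishes and the acceleration does not, so these times are isolated. Setting $F=0$ there, $F$ becomes a bounded continuous function of time. Integrating the inequality for $\dot F$ gives $\int_0^\infty g(\dot x,\dot x)\,dt<\infty$. The integrand has bounded derivative, hence it tends to zero. The omega-limit set is thus an invariant subset of the zero section, and it consists of fixed points. If $p$ is an isolated critical point, we take $B$ containing no other one, and the motion converges to $(p,0)$.

Suppose moreover that $U(x_k)<0$ for a sequence $x_k\to p$. By Theorem \ref{main}, the motion at rest at $x_k$ at time zero, followed backwards, first meets $\partial B$ at some time $-t_k$. Since $(p,0)$ is a fixed point, $t_k\to\infty$. The states at the times $-t_k$ have a limit point over $\partial B$, with zero energy, whose forward orbit stays in $B$. This is the required non-constant motion.
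\end{proof}

\begin{proof}[Proof of Proposition \ref{Chetaev}]
Let $V$ be the field of Theorem \ref{field} and let $\vartheta,\omega,W$ be as in Definition \ref{dominated}. Put $\Lambda=\log(1/|x|)$ and, for $\varepsilon\in(0,1)$ to be chosen,
$$V_\varepsilon=V-\varepsilon\Lambda W,\qquad F(x,v)=g_x(V_\varepsilon,v).$$
By the motion equation \eqref{motion},
$$\dot F=g(\nabla_vV_\varepsilon,v)-dU(V_\varepsilon)-d\mu(v,V_\varepsilon).$$
Write $a=g(v,v)^{1/2}$, $b=|U|^{1/2}$ and $q=(dU(W))^{1/2}$. We work at points with $U<0$, in a ball so small that $|x|$, $1/\Lambda$ and $\omega$ are at most $\varepsilon$. \textbf{The constants below do not depend on $\varepsilon$.}

We have $|v|\leq(1+C\varepsilon)a$ and $|\nabla_v(\Lambda W)|\leq C\Lambda|v|$. Also, $|U|\leq C|x|^l$ gives $\log(1/|U|)\geq l\Lambda-C$. Hence \eqref{V3}, \eqref{V2} and \eqref{V1} yield, respectively,
\begin{align*}
g(\nabla_vV_\varepsilon,v)&\geq\Lambda\,(1-C\varepsilon)\,a^2,\\
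-dU(V_\varepsilon)&\geq\Lambda\,\big((l-C\varepsilon)\,b^2+\varepsilon q^2\big),\\
|V_\varepsilon|&\leq\Lambda\,(1+C\varepsilon)\,|x|.
\end{align*}
The last inequality and \eqref{domination} bound the magnetic term, and we obtain
$$\frac{\dot F}{\Lambda}\geq a^2+lb^2-\vartheta\,\frac{l+2}{\sqrt2}\,ab+\varepsilon q^2-C\varepsilon\,(a^2+b^2+aq).$$
The condition $H\leq0$ means $a\leq\sqrt2\,b$. Since $l\geq2$, it implies
$$a^2+lb^2-\frac{l+2}{\sqrt2}\,ab=\big(\sqrt2\,b-a\big)\Big(\frac{l}{\sqrt2}\,b-a\Big)\geq0.$$
Using also $Caq\leq q^2+C^2a^2/4$, we arrive at
$$\dot F\geq\Lambda\,(1-\vartheta-C\varepsilon)\,(a^2+b^2).$$
Fix $\varepsilon$ with $1-\vartheta-C\varepsilon>0$. As $x\to0$ we have $\Lambda\to\infty$ and $V_\varepsilon\to0$, so both inequalities in the statement hold on a smaller ball.
\end{proof}

\section{Total instability II: sharpness of the magnetic hypothesis}

In this section we show that slightly stronger magnetic fields can confine motions of negative energy arbitrarily close to the equilibrium. The metric is the Euclidean one.

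\begin{proof}[Proof of Proposition \ref{sharp}]
Let $l=2k$ with $k$ odd, let $\beta>0$ and put $\varrho^2=x_1^2+x_2^2$. Consider in the plane the polynomial system
$$U=-\varrho^{2k},\qquad\mu=\frac{\beta}{k+1}\,\varrho^{k-1}(x_1\,dx_2-x_2\,dx_1).$$
Here $d\mu=\beta\varrho^{k-1}dx_1\wedge dx_2$, so that $|x|\,\|d\mu\|=\beta|U|^{1/2}$ and $d=l/2$. Zero is a regular value of the constant function $U_l|_{S^1}=-1$.

By \eqref{motion}, the clockwise uniform motion on the circle of radius $\varrho$ with speed $\sigma\varrho^k$ is a solution if and only if
$$\sigma^2-\beta\sigma+l=0,$$
and its energy is $(\sigma^2/2-1)\varrho^l$. If $\beta>(l+2)/\sqrt2$, the polynomial is positive at $0$ and negative at $\sqrt2$, so it has a root in between. Every circle around the origin then carries a periodic motion of negative energy. This proves the first two assertions.

For the last one, take $k=3$ and $\beta=7$, for which $\sigma=1$ is a root, and consider in $\R^3$ the same form $\mu$ with the potential
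$$U=x_3^2-(x_1^2+x_2^2)^3.$$
The origin is an isolated critical point, and now $l=2$ and $d=3$. The plane $x_3=0$ is invariant and contains the previous periodic motions.
\end{proof}

For this last potential, Theorem \ref{main} finds the exact order. With $W=x_3\partial_3$ we have $\varrho^6=|U|+dU(W)/2$ and $|x|\leq2\varrho$ on $\{U<0\}$ near the origin. Hence the magnetic field is dominated whenever $d\geq4$, while the example shows that $d=3$ is not enough.

\appendix

\section{Lipschitz families of ellipsoids}\label{ellipsoid_appendix}

In this appendix we prove Lemma \ref{ellipsoids}, using one covering of Whitney type for each axis.

\medskip\noindent\emph{Step 1: widths.}
For $j=1,\ldots,n$, define
$$\rho_j(x)=\min_{\dim E=j-1}\ \max_{w\in\Sigma(x)}\operatorname{dist}(w,E),$$
the minimum being over linear subspaces. These functions are positive on $\Omega$ and, by \eqref{Sigma_lipschitz}, $1$-Lipschitz. For $x\in\Omega$, John's Theorem gives a centered ellipsoid $J$ with $J\subset\Sigma(x)\subset\sqrt n\,J$. Its $j$-th longest semiaxis lies between $\rho_j(x)/\sqrt n$ and $\rho_j(x)$. Hence $\Sigma(x)$ contains $j$ orthogonal vectors of length $\rho_j(x)/\sqrt n$, and
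\begin{equation}\label{volume}
\operatorname{vol}\Sigma(x)\leq C\,\rho_1(x)\cdots\rho_n(x).
\end{equation}

\medskip\noindent\emph{Step 2: coverings.}
Fix $j$, and write $\rho=\rho_j$ and $\epsilon=1/(4n)$. Choose a maximal set $T_j\subset\Omega$ such that the open balls $B(z,\epsilon\rho(z)/3)$, $z\in T_j$, are disjoint. For each $x\in\Omega$ there is $z\in T_j$ with $|x-z|<\epsilon(\rho(x)+\rho(z))/3$, and therefore $|x-z|<\epsilon\rho(z)$. On the other hand, if $B(z,2\epsilon\rho(z))$ meets $B(x,\epsilon\rho(x))$, then $\rho(x)/2\leq\rho(z)\leq5\rho(x)/2$. Comparing volumes, at most $C$ points $z\in T_j$ have this property.

For $z\in T_j$, choose $j$ members of $\mathcal L$ whose values at $z$ are orthogonal and of length $\rho(z)/\sqrt n$. Multiply them by a cutoff function with values in $[0,1]$, equal to one on $B(z,\epsilon\rho(z))$, zero outside $B(z,2\epsilon\rho(z))$, and with Lipschitz constant $1/(\epsilon\rho(z))$. The chosen maps are bounded by $2\rho(z)$ on the larger ball, so the products are $C$-Lipschitz.

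Let $(X_\alpha)$ be the collection of all these products, for all $j$ and $z$. Then $X_\alpha(x)\in\Sigma(x)$, and each point of $\Omega$ has a neighbourhood on which all but at most $C$ of them vanish.

\medskip\noindent\emph{Step 3: the ellipsoids.}
Define on $\Omega$
$$M_0=\Big(\sum_\alpha X_\alpha X_\alpha^{T}\Big)^{1/2},$$
with eigenvalues $\sigma_1\geq\ldots\geq\sigma_n$. The set $M_0\B$ consists of the sums $\sum c_\alpha X_\alpha$ with $\sum c_\alpha^2\leq1$. Hence $M_0\B\subset C_1\Sigma$ for some constant $C_1$.

Given $x$ and $j$, take $z\in T_j$ with $|x-z|<\epsilon\rho_j(z)$, and form the $n\times j$ matrix whose columns are the maps attached to $z$. At $z$, its $j$ singular values equal $\rho_j(z)/\sqrt n$. From $z$ to $x$ it changes in norm by at most $\sqrt n\,\epsilon\rho_j(z)=\rho_j(z)/(4\sqrt n)$. Consequently
$$\sigma_j(x)\geq\frac{3\rho_j(z)}{4\sqrt n}\geq\frac{\rho_j(x)}{2\sqrt n}.$$
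Thus $M_0$ is positive definite and, by \eqref{volume}, the convex set $C_1M_0^{-1}\Sigma$ has volume at most $C$. Since this set contains $\B$, its diameter is at most $C$ as well. This proves $\Sigma\subset CM_0\B$.

\medskip\noindent\emph{Step 4: the derivative.}
The map $M_0$ is locally Lipschitz. At almost every point all the $X_\alpha$ are differentiable. Denote by a prime the derivative in a unit direction at such a point. Differentiating $M_0^2=\sum X_\alpha X_\alpha^T$ and taking components in an orthonormal eigenbasis at the point,
$$(\sigma_i+\sigma_k)\,(M_0')_{ik}=\sum_\alpha\big(X'_{\alpha,i}X_{\alpha,k}+X_{\alpha,i}X'_{\alpha,k}\big).$$
Since $\sum_\alpha X_{\alpha,i}^2=\sigma_i^2$ and $\sum_\alpha|X_\alpha'|^2\leq C$, the right hand side is at most $C(\sigma_i+\sigma_k)$ in absolute value. Hence $\|M_0'\|\leq C$.

\medskip\noindent\emph{Step 5: regularization.}
Let $(\chi_k)_{k\geq1}$ be a locally finite smooth partition of unity on $\Omega$ with compact supports. Let $M_k$ be a mollification of $M_0$ so fine that, on the support of $\chi_k$,
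$$\|M_k-M_0\|\leq\sigma_n/2,\qquad|d\chi_k|\,\|M_k-M_0\|\leq2^{-k}.$$
The map $M=\sum\chi_kM_k$ is smooth and positive definite, and its derivative
$$dM=\sum\chi_k\,dM_k+\sum(M_k-M_0)\,d\chi_k$$
is bounded. Moreover, $|M\xi-M_0\xi|\leq|M_0\xi|/2$ for every $\xi$. As $\xi\mapsto|M\xi|$ is the support function of $M\B$, we get $\frac12M_0\B\subset M\B\subset\frac32M_0\B$. Dividing $M$ by $3C_1/2$ completes the proof of Lemma \ref{ellipsoids}.\qed

\end{document}
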